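\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\KK}{\mathbb K}
\newcommand{\K}{\mathcal K}
\newcommand{\T}{\mathcal T}
\newcommand{\D}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ls}{\lesssim}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Scattering for von K\'arm\'an plates]{Global well-posedness and scattering for the von K\'arm\'an plate equations on the plane}
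\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the undamped von K\'arm\'an equations for an infinite elastic plate which is under uniform tension or rests on an elastic foundation. We prove that every solution of finite energy is global and approaches a linear wave in both time directions. The problem is $L^2$-critical on wave packets, whose envelopes solve a nonlocal Schr\"odinger equation of Davey--Stewartson type. We first prove large data scattering in $L^2$ for such equations with an arbitrary smooth nonnegative symbol, by an interaction Morawetz estimate. The remaining obstruction is then removed by a Morawetz estimate whose weight depends only on the variable transverse to the momentum.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{Statement of main results}
The deflection $w:\R\times\R^2\to\R$ of a thin elastic plate is governed by the von K\'arm\'an equations
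\begin{equation}\label{vK}
\p_t^2w+\Delta^2w-\tau\Delta w+\kappa w=[F,w],\qquad \Delta^2F=-[w,w].
\end{equation}
Here $[a,b]=\p_1^2a\,\p_2^2b+\p_2^2a\,\p_1^2b-2\p_1\p_2a\,\p_1\p_2b$, and $F$ is the Airy stress function, normalized by $\nabla^2F\in L^2$. The tension $\tau$ and the stiffness $\kappa$ of the foundation are constants, and we assume throughout that
\[
\tau\ge0,\qquad\kappa\ge0,\qquad\tau+\kappa>0 .
\]
The flow conserves
\begin{align*}
\text{Energy:}\quad&E=\frac12\int\big(w_t^2+|\Delta w|^2+\tau|\nabla w|^2+\kappa w^2\big)\,dx+\frac14\int|\Delta F|^2\,dx,\\
\text{Momentum:}\quad&\mathbf P=-\int w_t\nabla w\,dx .
\end{align*}
The energy space $\mathcal H$ is $H^2\times L^2$ if $\kappa>0$. It is $(\dot H^1\cap\dot H^2)\times L^2$, with $w$ taken modulo constants, if $\kappa=0$.

\begin{theorem}\label{main}
For all initial data in $\mathcal H$, the system \eqref{vK} has a unique solution $(w,w_t)\in C(\R;\mathcal H)$. It satisfies
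\[
\|\nabla w\|_{L^4(\R;W^{1,4}(\R^2))}\le C(E),
\]
and there are finite energy solutions $w^\pm$ of the linear equation $(\p_t^2+\Delta^2-\tau\Delta+\kappa)w^\pm=0$ such that
\[
\lim_{t\to\pm\infty}\|(w,w_t)(t)-(w^\pm,w_t^\pm)(t)\|_{\mathcal H}=0 .
\]
\end{theorem}

\begin{remark}
No smallness, symmetry or spatial decay is assumed. In particular, the plate carries no solitary waves or breathers of finite energy.
\end{remark}

\begin{remark}
The case $\tau=\kappa=0$ is not covered; see Section \ref{sec:remarks}.
\end{remark}

Although \eqref{vK} has no scaling symmetry, Theorem \ref{main} is a critical result. The envelope of a wide wave packet solves, in the limit, an $L^2$-critical equation
\begin{equation}\label{DS}
i\p_tA=q(D)A+(\K|A|^2)A,\qquad \K=k(D),\qquad (t,x)\in\R\times\R^2,
\end{equation}
in which $k$ is a homogeneous quartic polynomial divided by $|\xi|^4$. We therefore need the following theorem.

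\begin{theorem}\label{main2}
Let $q$ be a positive definite quadratic form. Let $k\in C^\infty(\R^2\setminus\{0\})$ be even, nonnegative and homogeneous of degree zero. Then for every $A(0)\in L^2(\R^2)$, equation \eqref{DS} has a unique global solution with $\|A\|_{L^4(\R\times\R^2)}\le C(\|A(0)\|_{2})$. This solution scatters in $L^2$.
\end{theorem}

\subsection{Background}
The system \eqref{vK} is the classical model for large deflections of plates. Lions \cite{Lions} constructed weak solutions on bounded domains, and Favini, Horn, Lasiecka and Tataru \cite{FHLT} proved uniqueness at the energy level. We refer to \cite{CM} for the Cauchy problem on the whole space. The long time theory, presented in the monograph \cite{CL}, concerns mainly damped plates. Undamped plates are a standard example of wave turbulence \cite{DJR}. We know of no earlier result that determines the asymptotics of large solutions without damping.

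For the semilinear beam equation $u_{tt}+\Delta^2u+u+|u|^{p-1}u=0$, Levandosky and Strauss \cite{LS} conjectured scattering. Pausader proved it in dimensions $d\ge5$ \cite{P1} and $2\le d\le4$ \cite{P2}, for subcritical powers $p>1+8/d$. The virial identity transverse to the momentum, which we use in Section \ref{sec:plate}, is the idea of \cite{P2}. Morawetz weights that ignore some of the variables are also used on product spaces in \cite{TV} and, for the bi-Laplacian, in \cite{YYZ}. For \eqref{vK} there are two further difficulties: the nonlinearity is nonlocal and contains derivatives, and it is critical at every nonzero frequency.

We use the concentration compactness method of Kenig and Merle \cite{KM}. The embedding of a mass-critical Schr\"odinger equation into another dispersive equation follows \cite{KKSV,KSV}. In those papers the limit is the ordinary NLS, whereas here it is \eqref{DS}.

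Theorem \ref{main2} is due to Dodson \cite{D1} for constant $k$. For the elliptic-elliptic Davey--Stewartson system it is due to Rosenzweig \cite{R}. See also \cite{MMRZ} for the mass-critical Hartree equation and \cite{W} for a recent new approach to the mass-critical NLS and to systems. We have not found our symbol treated in the literature, so we give a full proof. It follows Dodson's scheme \cite{D1,D2}: a long time Strichartz estimate is combined with a truncated interaction Morawetz estimate \cite{CKSTT,CGT} at a slowly varying scale. We obtain the long time estimate from a local smoothing inequality whose weight is transported by the solution. Related bilinear virial arguments appear in \cite{PV,IT,SZ}.

\subsection{Organization of the rest of this paper}
Section \ref{sec:est} collects linear estimates, and Section \ref{sec:wp} contains the well-posedness theory. Section \ref{sec:min} reduces both theorems to the exclusion of a minimal solution. Theorem \ref{main2} is proved in Section \ref{sec:env} and Theorem \ref{main} in Section \ref{sec:plate}. Section \ref{sec:remarks} lists some consequences and open questions.

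\subsection{Notations}
We write $\|f\|_p$ for the norm of $L^p(\R^2)$. The symbols $\|f\|_{L^p(I)}$ and $\|f\|_{L^p}$ denote space-time norms on $I\times\R^2$, where $I$ is omitted if it is clear from the context. The operator $P_{\le N}$ has symbol $\chi(\xi/N)$. Here $\chi$ is smooth, radially nonincreasing, equal to $1$ for $|\xi|\le1$ and equal to $0$ for $|\xi|\ge2$. We set $P_{>N}=1-P_{\le N}$, $f_{\le N}=P_{\le N}f$ and $f_{>N}=P_{>N}f$. For a square $Q$, the operator $P_Q$ has symbol $1_Q$. The spectrum of a function is the support of its Fourier transform. Implicit constants may depend on $\tau,\kappa,k$ and, from Section \ref{sec:min} on, on the energy or mass.

\section{Useful estimates}\label{sec:est}
Let $\omega(\xi)=(|\xi|^4+\tau|\xi|^2+\kappa)^{1/2}$; we also write $\omega$ for $\omega(D)$. Set
\[
u=\omega w+iw_t,\qquad v=\nabla w=\Gamma u:=\nabla\omega^{-1}\re u .
\]
This identifies $\mathcal H$ with $L^2(\R^2;\mathbb C)$, and $\|v\|_{H^1}\ls\|u\|_2$. Let $\nu(\xi)=\xi^\perp/|\xi|$. On symmetric tensor fields define the orthogonal projection $\PP$ by $\widehat{\PP\rho}=(\nu\cdot\hat\rho\,\nu)\,\nu\otimes\nu$. Since $[w,w]=-\nabla_i^\perp\nabla_j^\perp(v_iv_j)$, the stress tensor is
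\[
\sigma:=\nabla^\perp\otimes\nabla^\perp F=\PP(v\otimes v),
\]
and $[F,w]=\dv(\sigma v)$. Thus \eqref{vK} becomes
\begin{equation}\label{plate}
u_t=-i\omega u+i\dv\T(v),\qquad \T(v)=\PP(v\otimes v)v,\qquad E=\tfrac12\|u\|_2^2+\tfrac14\|\sigma\|_2^2 .
\end{equation}
For a real vector field $G$ we put
\[
\D_{t_0}G(t)=\Gamma\int_{t_0}^te^{-i(t-t')\omega}i\dv G(t')\,dt'=\int_{t_0}^t\frac{\sin((t-t')\omega)}{\omega}\nabla\dv G(t')\,dt' .
\]

\begin{lemma}[Strichartz estimates]\label{lem:str}
Let $m=|D|\la D\ra\omega^{-1}$. Then
\begin{equation}\label{disp}
\|me^{-it\omega}f\|_4\ls|t|^{-1/2}\|f\|_{4/3}.
\end{equation}
If $u_t=-i\omega u+i\dv G$, then
\begin{gather}
\|u\|_{L^\infty_tL^2_x}+\|mu\|_{L^4}+\|\Gamma u\|_{L^4_tW^{1,4}_x}\ls\|u(t_0)\|_2+\|G\|_{L^{4/3}_tW^{1,4/3}_x},\label{str1}\\
\|\D_{t_0}G\|_{L^4}\ls\big\||D|\la D\ra^{-1}G\big\|_{L^{4/3}}\ls\|G\|_{L^{4/3}}.\label{str2}
\end{gather}
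\end{lemma}
\begin{proof}
As a function of $r=|\xi|$,
\[
\omega'=\frac{2r^3+\tau r}{\omega},\qquad\omega''=\frac{2r^6+3\tau r^4+6\kappa r^2+\kappa\tau}{\omega^3}.
\]
Both derivatives are positive and vary by bounded factors on dyadic intervals, and $|\omega^{(l+1)}|\ls r^{-l}\omega'$. For such phases, \cite[Theorem 2.2]{GNT} states that the part of $e^{-it\omega}$ at frequencies $|\xi|\sim N$ maps $L^1$ to $L^\infty$ with norm $\ls|t|^{-1}(\omega'(N)\omega''(N)/N)^{-1/2}$. Here
\[
\omega'\omega''/r\ge2r^2(2r^2+\tau)\omega^{-2}\gtrsim m(r)^4 .
\]
Interpolation and Littlewood--Paley theory give \eqref{disp}.

As $m$ is a Mikhlin multiplier, \eqref{disp} also holds with $m^2$. The $TT^*$ argument and the Hardy--Littlewood--Sobolev inequality then bound the first two norms in \eqref{str1} by $\|u(t_0)\|_2+\|m^{-1}\dv G\|_{L^{4/3}}$. Finally, $\nabla\omega^{-1}$, $m^{-1}\dv$ and $\omega^{-1}\nabla\dv$ are Mikhlin multiples of $\la D\ra^{-1}m$, $\la D\ra$ and $|D|\la D\ra^{-1}m$, respectively.
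\end{proof}

Next we record a refinement of the type used in \cite{BV,MV}.

\begin{lemma}\label{lem:ref}
Let either $\Omega(\xi)=|\xi|^2$ and $\Sigma=\R^2$, or $\Omega=\omega$ and $\Sigma\Subset\R^2\setminus\{0\}$ a finite union of dyadic squares. If $f$ has spectrum in $\Sigma$, then
\[
\|e^{-it\Omega}f\|_{L^4}^4\ls_\Sigma\beta^{1/4}\|f\|_2^{15/4},\qquad\beta=\sup_{Q\subset\Sigma\ \mathrm{dyadic}}|Q|^{-1/2}\|e^{-it\Omega}P_Qf\|_{L^\infty}.
\]
\end{lemma}
\begin{proof}
In the second case we may assume that $\Sigma$ is a small square, on which $D^2\omega$ is close to a constant positive matrix. Write $u=e^{-it\Omega}f$ and $u_Q=P_Qu$. The Whitney decomposition gives $u^2=\sum u_Qu_{Q'}$, where the sum is over pairs of squares of equal side $r$ at distance $\sim r$. The space-time spectrum of $u_Qu_{Q'}$ lies in
\[
\{(-\varsigma,\zeta):\ \zeta\in Q+Q',\ \varsigma-2\Omega(\zeta/2)\sim r^2\}.
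\]
These sets have bounded overlap, so $\|u\|_{L^4}^4\ls\sum\|u_Qu_{Q'}\|_{L^2}^2$.

Tao's bilinear restriction theorem for elliptic phases \cite[Theorem 1.1 and Section 9]{T} gives, after rescaling,
\[
\|u_Qu_{Q'}\|_{L^{7/4}}\ls r^{-2/7}\|\hat f\|_{L^2(Q)}\|\hat f\|_{L^2(Q')}.
\]
Interpolation with the trivial bound $L^1\times L^1\to L^\infty$ yields $\|u_Qu_{Q'}\|_{L^{15/8}}\ls r^{-2/15}c_Qc_{Q'}$, where $c_Q=r^{-1/15}\|\hat f\|_{L^{15/8}(Q)}$. Since $\|u_Q\|_{L^\infty}\le r\beta$, we get $\|u_Qu_{Q'}\|_{L^2}^2\ls\beta^{1/4}(c_Qc_{Q'})^{15/8}$. We conclude with \cite[Theorem 1.3]{BV}, which states that
\[
\sum_Q\big(|Q|^{\frac12-\frac1a}\|\hat f\|_{L^a(Q)}\big)^b\ls\|f\|_2^b\qquad\text{for }1<a<2<b.\qedhere
\]
\end{proof}

The nonlocal terms in both Morawetz identities are commutators. Let $\KK$ be a self-adjoint matrix of Fourier multipliers that are smooth away from the origin and homogeneous of degree zero. For a Lipschitz vector field $X$ put $\cC_X=[\KK,X\cdot\nabla]$.

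\begin{lemma}\label{lem:cal}
We have $\|\cC_X\|_{L^2\to L^2}\ls\|\nabla X\|_\infty$. Moreover, uniformly for $f$ in compact subsets of $L^2$,
\[
\lim_{r\to\infty}\sup\big\{|\la\cC_Xf,f\ra|:\ |\nabla X|\le1\text{ on }\R^2,\ |\nabla X|\le1/r\text{ for }|x|\le r\big\}=0 .
\]
\end{lemma}
\begin{proof}
The first statement is Calder\'on's commutator theorem \cite{Cal}. By density, it suffices to prove the second when $\hat f\in C_c^\infty(\R^2\setminus\{0\})$. Then $\la\cC_Xf,f\ra$ is the integral of $X-X(0)$ against a fixed Schwartz function.
\end{proof}

\section{Well-posedness theory}\label{sec:wp}
A linear change of variables reduces \eqref{DS} to the case $q=|\xi|^2$. In Sections \ref{sec:wp} and \ref{sec:min} we treat this \emph{envelope equation} and the \emph{plate equation} \eqref{plate} together. For the plate, $\Omega=\omega$. For the envelope, we set
\[
\Omega=-\Delta,\quad u=v=A,\quad\Gamma=\mathrm{Id},\quad\T(A)=(\K|A|^2)A,\quad\D_{t_0}G=-i\int_{t_0}^te^{i(t-t')\Delta}G\,dt',
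\]
and we let $E$ denote $\frac12\|A\|_2^2$. Identifying $\mathbb C$ with $\R^2$, in both cases we have $\T(v)=\KK(v\otimes v)v$ with $\KK$ as in Lemma \ref{lem:cal}. Both equations take the form
\begin{equation}\label{int}
v=f+\D_{t_0}\T(v),\qquad f=\Gamma e^{-i(t-t_0)\Omega}u(t_0).
\end{equation}
The operator $\D_{t_0}$ is bounded from $L^{4/3}$ to $L^4$, and
\[
\|\T(a)-\T(b)\|_{L^{4/3}}\ls(\|a\|_{L^4}^2+\|b\|_{L^4}^2)\|a-b\|_{L^4}.
\]
In the next lemma, $f$ is an arbitrary function in $L^4$.

\begin{lemma}\label{lem:stab}
\textup{(i)} Solutions of $v=f+\D_{t_0}\T(v)$ in $L^4(I)$ are unique. If $\|f\|_{L^4(I)}$ is small, then there is a solution with $\|v\|_{L^4(I)}\le2\|f\|_{L^4(I)}$.

\textup{(ii)} Suppose $\tilde v=\tilde f+\D_{t_0}\T(\tilde v)$ and $\|\tilde v\|_{L^4(I)}\le L$. If $\|f-\tilde f\|_{L^4(I)}\le\eps(L)$, then $v$ exists on $I$, and $\|v-\tilde v\|_{L^4(I)}\le C(L)\|f-\tilde f\|_{L^4(I)}$.

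\textup{(iii)} Suppose $s_n\to s_*\in[-\infty,\infty]$ and the solutions $V_n=f+\D_{s_n}\T(V_n)$ are bounded in $L^4(\R)$. Then $V_n$ converges in $L^4(\R)$.
\end{lemma}
\begin{proof}
Part (i) is the contraction principle. For (ii), split $I$ into $O(1+L^4)$ intervals on which $\tilde v$ is small in $L^4$. Then solve for $v-\tilde v$ on them successively, moving away from $t_0$.

For (iii), let $I_{nl}$ be the interval between $s_n$ and $s_l$. As $n,l\to\infty$, the norm of $f$ in $L^4(I_{nl})$ tends to zero. By (i), so does that of $V_l$. Hence $(\D_{s_n}-\D_{s_l})\T(V_l)\to0$ in $L^4(\R)$, and (ii) shows that $V_n$ is a Cauchy sequence.
\end{proof}

For the envelope equation this gives the usual local theory in $C_tL^2_x\cap L^4$. The mass is conserved. A solution with finite $L^4$ norm on its forward lifespan is forward global and scatters. Regularity in $H^1$ persists, and for $H^1$ solutions $\|\nabla A\|_2^2+\frac12\la\K|A|^2,|A|^2\ra$ is conserved.

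\begin{proposition}\label{prop:gwp}
The plate equation is globally well-posed in $C(\R;L^2)$, and it conserves $E$. If $\|v\|_{L^4(\R)}\le L$, then $\|v\|_{L^4_tW^{1,4}_x}\le C(E,L)$ and $e^{it\omega}u(t)$ converges in $L^2$ as $t\to\pm\infty$.
\end{proposition}
\begin{proof}
We have $\|f\|_{L^4(I)}\ls|I|^{1/4}\|u(t_0)\|_2$ and
\begin{equation}\label{tame}
\|\T(v)\|_{L^{4/3}_tW^{1,4/3}_x}\ls\|v\|_{L^4}^2\|v\|_{L^4_tW^{1,4}_x}.
\end{equation}
By \eqref{str1}, on an interval whose length depends only on $\|u(t_0)\|_2$, the iteration in Lemma \ref{lem:stab}(i) stays in a ball of $L^4_tW^{1,4}_x$. This gives a solution $u\in C_tL^2_x$. The same estimates for differences give continuous dependence. Uniqueness holds because $u\in C_tL_x^2$ implies $v\in C_tL^4_x$.

By \eqref{str1}, $w_t\in L^4$ locally in time. Therefore
\[
\tfrac d{dt}E(u_{\le N})=\big\la P_{\le N}\dv\T(v)-\dv\T(v_{\le N}),P_{\le N}w_t\big\ra\to0\quad\text{in }L^1_{\rm loc}
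\]
as $N\to\infty$. So the energy is conserved and the solution is global. For the last statement, apply \eqref{str1} and \eqref{tame} on finitely many intervals on which $v$ is small in $L^4$.
\end{proof}

\section{Reduction to minimal solutions}\label{sec:min}
For either equation, let $E_c$ be the supremum of the numbers $E_0$ such that $\|v\|_{L^4}$ is uniformly bounded over all solutions with $E\le E_0$. By Lemma \ref{lem:stab}, $E_c>0$. Both theorems will follow once we show that $E_c=\infty$. We pass to subsequences freely.

\subsection{Frames}
A \emph{frame} is a sequence $(\lambda_n,\xi_n,c_n,t_n,x_n)$ of one of the following kinds.
\begin{itemize}
\item For the envelope: $\lambda_n>0$, $\xi_n\in\R^2$ and $c_n=2\xi_n$.
\item For the plate, a \emph{unit frame}: $\lambda_n=1$ and $\xi_n=c_n=0$.
\item For the plate, a \emph{packet frame}: $\lambda_n\to\infty$, $\xi_n\to\xi_*\ne0$ and $c_n=\nabla\omega(\xi_n)$.
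\end{itemize}
We assume that $s_n=-t_n/\lambda_n^2$ has a limit $s_*\in[-\infty,\infty]$. Put
\begin{gather*}
s=\frac{t-t_n}{\lambda_n^2},\qquad y=\frac{x-x_n-c_n(t-t_n)}{\lambda_n},\qquad G_nA(t,x)=\lambda_n^{-1}e^{i\theta_n}A(s,y),\\
\theta_n=\xi_n\cdot(x-x_n)-\Omega(\xi_n)(t-t_n),\qquad\Omega_n(\eta)=\lambda_n^2\big(\Omega(\xi_n+\eta/\lambda_n)-\Omega(\xi_n)\big)-\lambda_nc_n\cdot\eta .
\end{gather*}
In unit frames we take instead $\theta_n=0$ and $\Omega_n=\omega$. Then $G_n$ is an isometry of $L^4$, and the formula
\[
e^{-it\Omega}g_n\phi=G_n(e^{-is\Omega_n}\phi)
\]
defines a unitary operator $g_n$ on $L^2$. Except in packet frames, $G_n$ is a symmetry of the equation.

In a packet frame, $\Omega_n\to\Omega_*(\eta)=\frac12\eta\cdot D^2\omega(\xi_*)\eta$, which is positive definite. If $\hat\phi\in C_c^\infty$ and $b$ is smooth near $\xi_*$, then
\begin{equation}\label{linconv}
e^{-is\Omega_n}b(\xi_n+D/\lambda_n)\phi\to b(\xi_*)e^{-is\Omega_*}\phi\quad\text{in }L^4(\R\times\R^2).
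\end{equation}
Indeed, this is clear for bounded $s$. By \eqref{disp}, the $L^4_y$ norms are $O(|s|^{-1/2})$ uniformly in $n$.

A sequence $a_n$ that is bounded in $L^4$ is \emph{tight} in a frame if $|G_n^{-1}a_n|\le a+o_{L^4}(1)$ for a fixed $a\in L^4$. It \emph{vanishes} in the frame if $G_n^{-1}a_n\to0$ in $L^1_{\rm loc}$, and hence in $L^p_{\rm loc}$ for all $p<4$.

\begin{lemma}\label{lem:dec}
If $a_n$ is tight and $b_n$ vanishes in the same frame, then $\||a_n||b_n|\|_{L^2}\to0$ and
\[
\|\T(a_n+b_n)-\T(a_n)-\T(b_n)\|_{L^{4/3}}\to0 .
\]
\end{lemma}
\begin{proof}
Pass to the variables $(s,y)$, which preserve the form of $\T$. By approximation, we may assume that the $a_n$ are uniformly bounded and supported in a fixed ball. The first claim is then clear, and it disposes of all terms that contain $\KK(a_n\otimes b_n)$.

Next, $\KK(a_n\otimes a_n)$ is bounded in $L^4$, supported in a fixed time interval, and $O(|y|^{-2})$ at infinity. So its product with $b_n$ tends to zero in $L^{4/3}$.

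For $\KK(b_n\otimes b_n)a_n$, split $b_n\otimes b_n$ at $|y|=r$. The inner part tends to zero in $L^{4/3}$, locally in time. On the support of $a_n$, the outer part contributes $O(r^{-1}\|b_n(s)\|_4^2)$ to $\KK(b_n\otimes b_n)$. Let $n\to\infty$ and then $r\to\infty$.
\end{proof}

Two frames are \emph{orthogonal} if the quantity
\begin{equation}\label{orth}
\frac{\lambda_n}{\lambda_n'}+\frac{\lambda_n'}{\lambda_n}+\lambda_n|c_n-c_n'|+\frac{|t_n'-t_n|}{\lambda_n^2}+\frac{|x_n'-x_n-c_n(t_n'-t_n)|}{\lambda_n}
\end{equation}
tends to infinity.

\begin{lemma}\label{lem:orth}
If two frames are orthogonal, then a sequence that is tight in one vanishes in the other, and $g_n^{-1}g_n'\rightharpoonup0$. If \eqref{orth} is bounded, then a subsequence of $g_n^{-1}g_n'$ converges strongly to a unitary operator.
\end{lemma}
\begin{proof}
Let $B_n$ and $B_n'$ be the boxes $\{|s|,|y|\le r\}$ in the two frames. For the first claim it suffices to show that $\lambda_n^{-3}(\lambda_n')^{-1}|B_n\cap B_n'|\to0$. If this fails, then $\lambda_n\sim\lambda_n'$ and the boxes overlap during a time $\gtrsim\lambda_n^2$. This bounds \eqref{orth}.

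Now let $\hat\phi\in C_c^\infty(\R^2\setminus\{0\})$ and $g_n^{-1}g_n'\phi\rightharpoonup\psi$. The free wave $e^{-it\Omega}g_n'\phi$ is tight in the second frame, so it vanishes in the first. Its image under $G_n^{-1}$ converges in distributions to a free wave with data $\psi$. Hence $\psi=0$.

If \eqref{orth} is bounded, then the frames are of the same kind. Also $\lambda_n|\xi_n-\xi_n'|\ls1$, since $\nabla\Omega$ is injective on $\R^2\setminus\{0\}$ with invertible derivative. So $g_n^{-1}g_n'$ is a product of a phase, a dilation, a modulation, a translation and a flow $e^{is\Omega_n}$, all with bounded parameters.
\end{proof}

\subsection{Linear profiles}
\begin{lemma}\label{lem:prof}
Let $u_n$ be bounded in $L^2$. There are pairwise orthogonal frames and functions $\phi^j\in L^2$, with $\sum\|\phi^j\|_2^2<\infty$, such that for every $J$
\begin{equation}\label{Edec}
u_n=\sum_{j\le J}g_n^j\phi^j+r_n^J,\qquad E(u_n)=\sum_{j\le J}E(g_n^j\phi^j)+E(r_n^J)+o(1).
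\end{equation}
The waves $R_n^J=\Gamma e^{-it\Omega}r_n^J$ satisfy $\lim_J\limsup_n\|R_n^J\|_{L^4}=0$ for the envelope. For the plate they satisfy $\lim_J\limsup_n\|P_{>N}R_n^J\|_{L^4}=0$ for every $N>0$.
\end{lemma}
\begin{proof}
Let $\beta_J$ be the supremum of the norms of the weak limits of $g_n^{-1}r_n^J$, over all subsequences and frames. Choose such a limit $\phi^{J+1}$ with norm at least $\beta_J/2$, and subtract $g_n^{J+1}\phi^{J+1}$. If $\beta_J=0$, the process stops. By Lemma \ref{lem:orth} and induction, the frames are pairwise orthogonal and $(g_n^j)^{-1}r_n^J\rightharpoonup0$ for $j\le J$. The squared $L^2$ norms decouple at each step, so $\beta_J\to0$.

Suppose $Q_n$ is a square with center $\xi_n$ and side $1/\lambda_n$. Then $|Q_n|^{-1/2}|e^{-it_n\Omega}P_{Q_n}r_n^J(x_n)|$ is a constant times $|\la r_n^J,g_n\psi\ra|$, where $\hat\psi$ is the indicator of the unit square. For the plate with $\lambda_n$ bounded, we use a unit frame and a strongly convergent sequence of test functions instead. So the quantity $\beta$ of Lemma \ref{lem:ref} is asymptotically $O(\beta_J)$. This gives the claims on $R_n^J$, because for the plate $\|P_{>N'}R_n^J\|_{L^4}\ls1/N'$ by \eqref{str1}.

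It remains to decouple $\|\sigma\|_2^2$ at each step. In a packet frame, or if $s_*=\pm\infty$, Bernstein's inequality or \eqref{disp} gives $\|\Gamma g_n\phi\|_4\to0$, and there is nothing to prove. Otherwise, after a translation, $\Gamma g_n\phi\to a$ in $H^1$, while the new remainder gives $b_n\rightharpoonup0$ in $H^1$. Then $a\otimes b_n\to0$ and $b_n\otimes b_n\rightharpoonup0$ in $L^2$, and the claim follows.
\end{proof}

\subsection{Wave packets}
We call a profile $g_n\phi$ \emph{good} if there is a sequence $V_n$, tight in its frame, such that
\begin{equation}\label{good}
V_n=\Gamma e^{-it\Omega}g_n\phi+\D_0\T(V_n)+o_{L^4(\R)}(1).
\end{equation}

\begin{lemma}\label{lem:packet}
Assume Theorem \ref{main2}. Then every profile in a packet frame is good.
\end{lemma}
\begin{proof}
Let $\omega_*=\omega(\xi_*)$ and $z=\xi_*/\omega_*$. Consider \eqref{DS} with
\[
q=\Omega_*,\qquad k(\eta)=\frac{(\xi_*\cdot\nu(\eta))^4}{4\omega_*^3}\ge0 .
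\]
By Theorem \ref{main2} and Lemma \ref{lem:stab}(iii), there is $A\in L^4(\R\times\R^2)$ such that
\begin{equation}\label{Aeq}
A=e^{-is\Omega_*}\phi-i\int_{s_n}^se^{-i(s-s')\Omega_*}(\K|A|^2)A\,ds'+o_{L^4}(1).
\end{equation}
We take $V_n=z\re(iG_nA)$, which is tight. By \eqref{linconv} and density,
\begin{equation}\label{linpart}
\Gamma e^{-it\omega}g_n\phi=z\re\big(iG_ne^{-is\Omega_*}\phi\big)+o_{L^4}(1).
\end{equation}

We have $V_n\otimes V_n=\frac12\lambda_n^{-2}(|A|^2-\re(e^{2i\theta_n}A^2))\,z\otimes z$. Since $\nu(2\xi_*)\cdot z=0$, Plancherel's theorem and dominated convergence show that $\PP$ maps the oscillating term to $o_{L^2}(1)$. Hence
\[
\T(V_n)=\tfrac i2\lambda_n^{-2}\big(G_nB-\overline{G_nB}\big)+o_{L^{4/3}}(1),\qquad B=\tfrac12A\,\PP(|A|^2z\otimes z)z\in L^{4/3},
\]
and $\frac12\xi_*\cdot B=(\K|A|^2)A$. We claim that for every $B\in L^{4/3}$,
\begin{equation}\label{duh}
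\D_0\Big[\tfrac i2\lambda_n^{-2}\big(G_nB-\overline{G_nB}\big)\Big]=z\re\Big(iG_n\Big[-\frac i2\int_{s_n}^se^{-i(s-s')\Omega_*}\xi_*\cdot B\,ds'\Big]\Big)+o_{L^4}(1).
\end{equation}
Together with \eqref{Aeq} and \eqref{linpart}, this proves \eqref{good}.

By \eqref{str2} and density, we may take $B=b(s)\psi(y)$ with $b,\hat\psi\in C_c^\infty$. The term $G_nB$ then gives the right side of \eqref{duh}, by \eqref{linconv} and Minkowski's inequality in $s'$. The spatial Fourier transform of $\lambda_n^{-2}\overline{G_nB}$ has the form
\[
\lambda_n^{-2}\,\bar b(s)\,e^{it\varpi_n(\xi)}h_n(\xi),\qquad\varpi_n(\xi)=\omega(\xi_n)-c_n\cdot(\xi+\xi_n),
\]
where $h_n$ is bounded in $L^2$ and supported in $|\xi+\xi_n|\ls1/\lambda_n$. On this set $\omega+\varpi_n\to2\omega_*>0$, so we may integrate by parts in time in the Duhamel integral. This produces three terms:
\begin{itemize}
\item a free wave with data $O_{L^2}(\lambda_n^{-2})$;
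\item a Duhamel term with forcing $O_{L^1_tL^2_x}(\lambda_n^{-2})$;
\item a term of size $O_{L^\infty_tL^2_x}(\lambda_n^{-2})$, with the spectrum of $h_n$, supported in a time interval of length $O(\lambda_n^2)$.
\end{itemize}
By the Strichartz and Bernstein inequalities, each is $O(\lambda_n^{-2})$ in $L^4$.
\end{proof}

\subsection{Minimal solutions}
Below, the \emph{symmetries} are the translations for the plate. For the envelope they are the translations, modulations and $L^2$-preserving dilations.

\begin{proposition}\label{prop:min}
Suppose $E_c<\infty$. In the case of the plate, assume also Theorem \ref{main2}. Let $\mathcal Z$ be the set of data with $E=E_c$ whose maximal solutions have $\|v\|_{L^4}=\infty$ both forward and backward in time. Then $\mathcal Z$ is nonempty and invariant under the flow. It is the orbit under the symmetries of a compact set $\mathcal Z_0\subset L^2$.
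\end{proposition}
\begin{proof}
Let $u_n$ be solutions with $\limsup E(u_n)\le E_c$ whose norms $\|v_n\|_{L^4}$ tend to infinity, or are infinite, on both sides of $t=0$. Such sequences exist by the definition of $E_c$ and a time translation. We show that $u_n(0)$ subconverges modulo symmetries. Apply Lemma \ref{lem:prof} to $u_n(0)$.

\emph{Step 1. Some profile is not good.} Suppose all are good, with sequences $V_n^j$. By Lemma \ref{lem:stab}, $\limsup_n\|V_n^j\|_{L^4}\ls\|\phi^j\|_2$ for large $j$. Let $U_n^J=\sum_{j\le J}V_n^j$. Lemmas \ref{lem:dec} and \ref{lem:orth} give
\[
U_n^J=\Gamma e^{-it\Omega}\big(u_n(0)-r_n^J\big)+\D_0\T(U_n^J)+o_{L^4}(1),\qquad\limsup_n\|U_n^J-U_n^{J_0}\|_{L^4}^4\ls\sum_{j>J_0}\|\phi^j\|_2^4
\]
for $J\ge J_0$ large. Choose $J_n\to\infty$ and $N_n\to0$ so slowly that these relations hold with $J=J_n$, and that $R_n^{J_n}-L_n\to0$ in $L^4$. Here $L_n=0$ for the envelope and $L_n=P_{\le N_n}R_n^{J_n}$ for the plate.

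For the plate, $L_n$ vanishes in each fixed frame. In a unit frame this follows from $\|L_n\|_{L^\infty}\ls N_n$. In a packet frame, rotate so that $c_n=|c_n|e_1$. Since $\omega'$ is strictly increasing, $|c_n|-\p_1\omega\gtrsim1$ for $|\xi|\le2N_n$. Plancherel's theorem in $(t,x_2)$ then gives
\[
\sup_{x_1}\iint|L_n(t,x_1+|c_n|t,x_2)|^2\,dt\,dx_2\ls1 .
\]
So $G_n^{-1}L_n=O(\lambda_n^{-1/2})$ in $L^2_{\rm loc}$.

Apply Lemma \ref{lem:dec} with $J_0$ fixed, and then let $J_0\to\infty$. We get
\[
\T(U_n^{J_n}+L_n)-\T(U_n^{J_n})-\T(L_n)\to0\quad\text{in }L^{4/3}.
\]
Also $\|\D_0\T(L_n)\|_{L^4}\ls N_n$ by \eqref{str2}. Thus $U_n^{J_n}+L_n$ is bounded in $L^4$ and solves the equation for $v_n$ up to $o_{L^4}(1)$. By Lemma \ref{lem:stab}(ii), $v_n$ is bounded in $L^4$, a contradiction.

\emph{Step 2. Compactness.} Let $g_n\phi$ be a profile which is not good. By Lemma \ref{lem:packet}, its frame is not a packet frame, so $G_n$ is a symmetry of the equation. If $\lim E(g_n\phi)<E_c$, then the solutions with data $g_n\phi$ are bounded in $L^4$. They are tight by Lemma \ref{lem:stab}(iii), so the profile would be good. Hence $E(g_n\phi)\to E_c$, and \eqref{Edec} gives $u_n(0)-g_n\phi\to0$ in $L^2$.

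If $s_*=\pm\infty$, the free evolution of $u_n(0)$ would be small in $L^4$ on a half-line, and so would $v_n$. Thus $s_*$ is finite, and $u_n(0)$ converges modulo symmetries. By Lemma \ref{lem:stab}(ii), the limit lies in $\mathcal Z$.

It follows that $\mathcal Z$ is nonempty, closed and sequentially compact modulo symmetries. Symmetries that tend to infinity converge weakly to zero. So, for $c>0$ small, we may take $\mathcal Z_0=\{f\in\mathcal Z:|\la f,e^{-|x|^2}\ra|\ge c\}$.
\end{proof}

\section{Morawetz estimates and scattering for the envelope equation}\label{sec:env}
In this section we prove Theorem \ref{main2}. We assume that $E_c<\infty$ for
\[
iA_t+\Delta A=(\K|A|^2)A
\]
and derive a contradiction in five steps.

\subsection{Step 1: The minimal solution}
Take a solution with data in $\mathcal Z$, and let $m_0$ be its mass. Cut its forward lifespan into intervals $J_j=[t_j,t_{j+1}]$, $j\ge0$, with $\|A\|_{L^4(J_j)}=1$. Put $N_j=|J_j|^{-1/2}$.

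For data in $\mathcal Z_0$, the times at which $\|A\|_{L^4}^4$ reaches a given value depend continuously on the data. Hence there are $x_j,\xi_j$ such that the rescaled solutions $A_j=G_j^{-1}A$, with parameters $(N_j^{-1},\xi_j,2\xi_j,t_j,x_j)$, form a precompact subset of $C([0,1];L^2)\cap L^4([0,1])$. For the same reason $N_{j+1}\sim N_j$. Comparing the Fourier concentration of $A(t_{j+1})$ near $\xi_j$ and near $\xi_{j+1}$ gives
\[
|\xi_{j+1}-\xi_j|\ls N_j .
\]

We may assume that $N_j\le1$ for all $j$. If $N_j$ is bounded, this is a rescaling. Otherwise, normalize $A$ at times $t_j$ for which $N_j=\max_{i\le j}N_i\to\infty$, pass to a limit, and reverse time.

A \emph{block} is a finite union $I$ of consecutive intervals $J_j$. We write $K(I)=\sum_{J_j\subset I}N_j$, and $\xi_I$ for the first of the $\xi_j$. Thus $|\xi_j-\xi_I|\ls K(I)$ for $J_j\subset I$.

\subsection{Step 2: Local smoothing along the solution}
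In this step the projections $P_{\le M}$ may be centered at any frequency $\xi$. By Galilean invariance we take $\xi=0$. Define
\[
W_M=M^2\la M\cdot\ra^{-2}*|A_{\le M}|^2 .
\]
Write $f^\sharp=|f|+M'^2\la M'\cdot\ra^{-10}*|f|$, at a scale $M'\gtrsim M$ that will be clear from the context. We use three elementary facts.
\begin{itemize}
\item We have $W_M(x+x')\ls\la Mx'\ra^2W_M(x)$. Hence the map $f\mapsto f^\sharp$ is bounded on $L^2(W_M^{\pm1}dx)$. So is $b(D/M')$ for any symbol $b$ of order zero.
\item We have $(A_{\le M}^\sharp)^2+|\K|A_{\le M}|^2|\ls W_M$, since the kernel of $\K P_{\le4M}$ is $O(M^2\la Mx\ra^{-2})$.
\item We have $W_M\ls W_{M'}$ for $4M\le M'\le64M$. This remains true if the two centers differ by at most $M$.
\end{itemize}
For a small constant $\gamma>0$ let
\[
\cS_\gamma(H,I)=\sup_{H'\ge H}\Big(\|A_{>H'}\|_{L^\infty_tL^2_x(I)}+\|A_{>H'}\|_{L^4(I)}+\|W_{\gamma H'}^{1/2}A_{>H'}\|_{L^2(I)}\Big).
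\]
Implicit constants do not depend on $\gamma$ unless indicated. We write $\cS^\xi$ to display the center. The three facts give $\cS_\gamma\ls\cS_{16\gamma}$ and
\begin{equation}\label{recenter}
\cS_\gamma^\xi(H,I)\ls\cS_{16\gamma}^{\xi'}(H/4,I)\qquad\text{if }|\xi-\xi'|\le\gamma H .
\end{equation}
Splitting $A=A_{\le\gamma N}+A_{>\gamma N}$, we also get
\begin{equation}\label{bil}
\|A^\sharp A_{>N}^\sharp\|_{L^2(I)}\ls\cS_\gamma(\gamma N,I)\qquad\text{if }\cS_\gamma(\gamma N,I)\le1 .
\end{equation}

The low frequency part solves
\[
(i\p_t+\Delta)A_{\le M}=(\K|A_{\le M}|^2)A_{\le M}+\mathcal R_M,\qquad\mathcal R_M=P_{\le M}\T(A)-\T(A_{\le M}).
\]
Let $e_M(t)$ be the supremum of $|\int b\,\mathcal R_M\,\overline{TA_{\le M}}\,dx|$ over $T\in\{1,M^{-1}\p_1,M^{-1}\p_2\}$ and over all $b$ with $|b|\le1$ and spectrum in $|\xi|\le M/4$.

\begin{lemma}\label{lem:err}
We have $\int_Ie_M\,dt\ls\|A\|_{L^4(I)}^4$. If $s=\cS_\gamma(\gamma^2M/16,I)\le1$, then $\int_Ie_M\,dt\ls_\gamma s^2$.
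\end{lemma}
\begin{proof}
Write $P=P_{\le M}$. The integral in question is the value at $f_1=\dots=f_4=A$ of
\[
\int b\,\Big[P\big(\K(f_1\bar f_2)f_3\big)-\K(Pf_1\overline{Pf_2})Pf_3\Big]\overline{TPf_4}\,dx .
\]
Each of its two parts is $\ls\|f_1^\sharp f_2^\sharp\|_2\|f_3^\sharp f_4^\sharp\|_2$. This proves the first bound.

For the second, expand $A=\ell+g$ with $\ell=A_{\le M/16}$. If three of the arguments equal $\ell$, then every frequency on which $P$ acts is smaller than $M$, and the two parts cancel. If each of the pairs $(f_1,f_2)$ and $(f_3,f_4)$ contains a $g$, we use \eqref{bil}.

There remain the terms in which one pair is $(g,g)$ and the other is $(\ell,\ell)$. Let $\ell'=A_{\le\gamma M/16}$, so that $\ell-\ell'=A_{>\gamma M/16}-g$. By \eqref{bil} we may replace $(\ell,\ell)$ by $(\ell',\ell')$. Now let $\K$ act on the product that contains the two factors $\ell'$. This product has spectrum in $|\xi|\le M$, so the result is pointwise $\ls_\gamma W_{\gamma M/16}$. These terms therefore contribute $\ls_\gamma\|W_{\gamma M/16}^{1/2}\,g^\sharp\|_{L^2(I)}^2\ls s^2$.
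\end{proof}

\begin{lemma}\label{lem:kato}
Suppose $M/H$ is small and $\int_Ie_M\,dt\ls1$. Let $ih_t+\Delta h=F_1+F_2$ on $I$, where $h$, $F_1$, $F_2$ have spectrum in $|\xi|\ge H$. Then for any $t_0\in I$,
\[
\|h\|_{L^\infty_tL^2_x\cap L^4}+\Big(\frac HM\Big)^{\frac12}\|W_M^{1/2}h\|_{L^2}\ls\|h(t_0)\|_2+\|F_1\|_{L^{4/3}}+\Big(\frac MH\Big)^{\frac12}\|W_M^{-1/2}F_2\|_{L^2}.
\]
\end{lemma}
\begin{proof}
By a smooth partition of unity in frequency and by symmetry, we may assume that all spectra lie in $\xi_1\ge H/2$. Let $q_1(z)=\sin(z/8)/z$ and $q_2(z)=q_1(z-4\pi)$. Let $\vartheta$ be a primitive of $q_1^2+q_2^2$. Then $\vartheta$ is bounded, $\vartheta'\sim\la z\ra^{-2}$, and $\vartheta$ has spectrum in $[-\frac14,\frac14]$. Put
\[
\Phi(t,x_1)=\int\vartheta(M(x_1-y_1))\,|A_{\le M}(t,y)|^2\,dy,\qquad\Phi'=\p_1\Phi .
\]
Then $|\Phi|\ls1$ and $W_M\ls M\Phi'$. The local mass identity
\[
\p_t|A_{\le M}|^2=-2\dv\im(\bar A_{\le M}\nabla A_{\le M})+2\im(\bar A_{\le M}\mathcal R_M)
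\]
and Bernstein's inequality with the weight $\vartheta'$ give $|\p_t\Phi|\ls M\Phi'+e_M$.

For $q=q_i(M(x_1-y_1))$, the function $qh$ has spectrum in $\xi_1\ge H/4$. Hence
\[
\int q^2\im(\bar h\p_1h)\,dx=\int\im\big(\overline{qh}\,\p_1(qh)\big)\,dx\ge\frac H4\|qh\|_2^2 .
\]
With $F=F_1+F_2$, it follows that
\[
\frac d{dt}\int\Phi|h|^2\,dx\ge\Big(\frac H2-CM\Big)\int\Phi'|h|^2\,dx-Ce_M\|h\|_2^2-C\int|h||F|\,dx .
\]
Together with the mass identity for $h$, this yields
\[
\|h\|_{L^\infty_tL^2_x}^2+\frac HM\|W_M^{1/2}h\|_{L^2}^2\ls\|h(t_0)\|_2^2+\iint|h||F|\,dx\,dt .
\]
If $F_2=0$, we conclude by H\"older's inequality and the Strichartz estimate. If $F_1=0$, the Cauchy--Schwarz inequality gives everything except the $L^4$ bound for the Duhamel term. That bound is dual to the bound for $\|W_M^{1/2}h\|_{L^2}$ in terms of $F_1$, with time reversed.
\end{proof}

\begin{lemma}\label{lem:rec}
There is $\eta_0(\gamma)>0$ such that, if $\cS_\gamma(\gamma^3H,I)\le\eta_0$, then
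\[
\cS_{16\gamma}(H,I)\ls\inf_{t\in I}\|A_{>H}(t)\|_2+\gamma^{1/2}\cS_\gamma(H/4,I)+\cS_\gamma(\gamma^3H,I)^2 .
\]
\end{lemma}
\begin{proof}
The right side is nonincreasing in $H$, so it suffices to bound the term $H'=H$ in the supremum. Let $s=\cS_\gamma(\gamma^3H,I)$ and $M=16\gamma H$. By Lemma \ref{lem:err}, we may apply Lemma \ref{lem:kato} to $h=A_{>H}$.

Write $A=\ell+g$ with $\ell=A_{\le\gamma H/4}$. In $P_{>H}\T(A)$, the term $\T(\ell)$ drops out. In the terms that are linear in $g$, we may replace $g$ by $g'=A_{>H/4}$. We therefore take
\begin{align*}
F_1&=P_{>H}\big[\K(|g|^2+2\re\bar\ell g)\,g\big],\\
F_2&=P_{>H}\big[(\K|\ell|^2)g'+\K(2\re\bar\ell g'+|g|^2)\,\ell\big].
\end{align*}
By \eqref{bil}, $\|F_1\|_{L^{4/3}}\ls s^2$. Since $|\ell|^2+|\K|\ell|^2|\ls W_{\gamma H/4}\ls W_M$, we have
\[
\|W_M^{-1/2}F_2\|_{L^2}\ls\|W_{\gamma H/4}^{1/2}\,g'\|_{L^2}+\|g\|_{L^4}^2\ls\cS_\gamma(H/4,I)+s^2.\qedhere
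\]
\end{proof}

\subsection{Step 3: The long time Strichartz estimate}
\begin{proposition}\label{prop:lts}
Let $\gamma$ be small, and let $\eta$ be small depending on $\gamma$. There is $\eps>0$ such that
\[
\cS_{16\gamma}^{\xi_I}(H,I)\le\eta\qquad\text{for every block $I$ with }K(I)\le\eps H .
\]
Moreover, the supremum of the left side over these blocks tends to zero as $H\to\infty$.
\end{proposition}
\begin{proof}
First let $I=J_j$. Then $\int_Ie_M\,dt\ls1$ for all $M$. Apply Lemma \ref{lem:kato} with $F_1=P_{>H}\T(A)$. By the compactness of $\{A_j\}$, we get $\cS_{16\gamma}^{\xi_j}(H,J_j)\to0$ as $H/N_j\to\infty$, uniformly in $j$.

We now argue by induction on the number of intervals in $I$. We may take $H=K(I)/\eps$. Let $\Lambda\in\{4,\gamma^{-3}\}$. Split $I$ into $O(\Lambda)$ blocks $I'$, each of which is a single interval or satisfies $K(I')\le\eps H/(4\Lambda)$. If $\eps$ is small, the induction hypothesis or the previous paragraph gives
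\[
\cS_{16\gamma}^{\xi_{I'}}(H/(4\Lambda),I')\le\eta .
\]
Also $|\xi_I-\xi_{I'}|\ls\eps H$, so \eqref{recenter} applies. We obtain $\cS_\gamma^{\xi_I}(H/\Lambda,I)\ls\Lambda\eta$. Lemma \ref{lem:rec} now yields
\[
\cS_{16\gamma}^{\xi_I}(H,I)\le o_{\eps\to0}(1)+C\gamma^{1/2}\eta+C\gamma^{-6}\eta^2\le\eta .
\]

Let $\alpha\le\eta$ be the upper limit of the supremum as $H\to\infty$. Since $N_j\le1$, for large $H$ all the blocks $I'$ above satisfy $K(I')\le\eps H/(4\Lambda)$, and the infimum in Lemma \ref{lem:rec} tends to zero. The same argument therefore gives $\alpha\le C\gamma^{1/2}\alpha+C\gamma^{-6}\alpha^2\le\alpha/2$. So $\alpha=0$.
\end{proof}

\subsection{Step 4: The case $\sum N_j<\infty$}
In this case $N_j\to0$ and $\xi_j$ converges. After a Galilean transformation, $\xi_j\to0$. Then $\|A_{>H}(t)\|_2\to0$ as $t\to\infty$, for each $H>0$. Fix $j$ and put
\[
H_j=4\eps^{-1}\sum_{i\ge j}N_i,\qquad\alpha(H)=\cS_\gamma^0(H,[t_j,\infty)).
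\]
By Proposition \ref{prop:lts} and \eqref{recenter}, $\alpha(H)\ls\eta$ for $H\ge H_j$. Apply Lemma \ref{lem:rec} on $[t_j,t_l]$ and let $l\to\infty$. For $\gamma$ and $\eta$ small enough, we get
\[
\alpha(H)\le\tfrac1{32}\alpha(H/4)+\tfrac12\gamma^6\alpha(\gamma^3H)\qquad\text{for }H\ge\gamma^{-3}H_j .
\]
By induction, $\alpha(H)\ls_\gamma(H_j/H)^2$ for $H\ge H_j$. Hence $\|\nabla A(t_j)\|_2\ls_\gamma H_j\to0$. The conserved quantity $\|\nabla A\|_2^2+\frac12\la\K|A|^2,|A|^2\ra$ is comparable to $\|\nabla A\|_2^2$, so it vanishes. Thus $A=0$, a contradiction.

\subsection{Step 5: The interaction Morawetz estimate}
It remains to exclude the case $\sum N_j=\infty$. We fix $\gamma,\eta,\eps$ and may assume that $\xi_0=0$. Let
\[
I=J_0\cup\dots\cup J_l,\qquad K=K(I),\qquad H=16K/(\eps\gamma^2),\qquad B=A_{\le H}.
\]
We will let $l\to\infty$, so that $K\to\infty$. By Proposition \ref{prop:lts} and Lemma \ref{lem:err},
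\begin{equation}\label{small}
\int_Ie_H\,dt=o(1).
\end{equation}
For $j\le l$ we have $|\xi_j|\le H/2$. So $G_j^{-1}B-A_j\to0$ in $C([0,1];L^2)\cap L^4([0,1])$, uniformly in $j$. By compactness, $\|(\nabla-i\xi_j)B(t)\|_2=o(H)$ on $J_j$, again uniformly.

\emph{The scale of the weight.} For a large integer $L$ put
\[
\tilde N_j=\max_S\,\min_{i\in S}N_i,
\]
where $S$ ranges over the sets of $L$ consecutive nonnegative integers that contain $j$. Then $C^{-L}N_j\le\tilde N_j\le N_j$. Shifting $S$ by one shows that $\tilde N_{j+1}\sim\tilde N_j$. It also shows that if $\tilde N_j\ne\tilde N_{j+1}$, then the smaller of the two equals the corresponding $N_i$; hence $\tilde N_j\sim N_j$ in this case. Every superlevel set of $\tilde N$ is a union of runs of length at least $L$. Integrating over the levels gives
\begin{equation}\label{TV}
\sum_{j\le l}|\tilde N_{j+1}-\tilde N_j|\le2+\frac2L\sum_{j\le l}\tilde N_j .
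\end{equation}
For a large constant $R$, let $\mu(t)$ be the piecewise linear function with $\mu(t_j)=\tilde N_j/R$. Then
\begin{equation}\label{mu}
\int_{J_j}\frac{\dot\mu^2}{\mu^3}\,dt\ls R\,|\tilde N_{j+1}-\tilde N_j| .
\end{equation}

\emph{The Morawetz action.} Let $a=\varphi*|\cdot|$. Here $\varphi\ge0$ is a radial Schwartz function with spectrum in the unit ball, normalized so that $D^2a(0)=\mathrm{Id}$. Then $a$ is even and convex, and all its derivatives of positive order are bounded. Moreover,
\[
z\cdot D^2a(z)z\le\int\varphi(y)\frac{|y|^2}{|z-y|}\,dy\ls1 .
\]
With $\rho=|B|^2$, $p=\im(\bar B\nabla B)$ and $z=\mu(t)(x-y)$, define
\[
\mathcal M(t)=\iint\nabla a(z)\cdot p(t,x)\,\rho(t,y)\,dx\,dy .
\]
As $\nabla a$ is odd, $p$ may be replaced by $p-\xi_j\rho$. Hence $\sup_I|\mathcal M|=o(H)$.

Introduce the tensor product $\Psi=B(x)B(y)$, and put
\[
Z=(\nabla_x-\nabla_y)\Psi,\qquad\mathcal Q=\iint\bar Z\cdot D^2a(z)Z\,dx\,dy\ge0,\qquad X=\nabla a(\mu\,\cdot)*\rho .
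\]
With $\mathcal R=\mathcal R_H$, the local conservation laws are
\begin{align*}
\p_t\rho&=-2\dv p+2\im(\bar B\mathcal R),\\
\p_tp&=-2\dv\re(\nabla\bar B\otimes\nabla B)+\tfrac12\nabla\Delta\rho-\rho\nabla\K\rho+\re(\bar{\mathcal R}\nabla B-\bar B\nabla\mathcal R).
\end{align*}
Integration by parts gives
\begin{equation}\label{mor}
\begin{split}
\dot{\mathcal M}={}&\mu\mathcal Q-\mu^3\iint\Delta^2a(z)|\Psi|^2+\frac{\dot\mu}{2\mu}\iint z\cdot D^2a(z)\im(\bar\Psi Z)-\int\rho\,X\cdot\nabla\K\rho\\
&+\re\int\big(2X\cdot\nabla\bar B+\bar B\dv X\big)\mathcal R-2\int\big(\nabla a(\mu\,\cdot)*p\big)\im(\bar B\mathcal R),
\end{split}
\end{equation}
where the last convolution includes a scalar product.

\emph{The error terms.} The coefficients in the second line of \eqref{mor} have spectrum in $|\xi|\le\mu\le H/4$. So this line is $O(He_H)$. The second term is $O(\mu^3)$. By the Cauchy--Schwarz inequality, the third term is at most $\frac12\mu\mathcal Q+C\dot\mu^2/\mu^3$ in absolute value.

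\emph{The main term.} We claim that $\mathcal Q\gtrsim N_j^2$ on $J_j$ when $R$ and $H$ are large. Let $Y(x)=x\,\chi(N_jx/r)$. By compactness, we can fix $r$, independent of $j$, such that
\[
m_0^2\le\iint(\dv Y)(x-y)\,|\Psi|^2=-\iint Y(x-y)\cdot\re(\bar\Psi Z).
\]
For large $R$ we have $D^2a(z)\ge\frac12\mathrm{Id}$ on the support of $Y(x-y)$. So the right side is $\ls rN_j^{-1}\mathcal Q^{1/2}$, which proves the claim.

\emph{The nonlocal term.} With $\cC_X=[\K,X\cdot\nabla]$,
\[
-\int\rho\,X\cdot\nabla\K\rho=\frac12\la\cC_X\rho,\rho\ra+\frac12\int(\dv X)\,\rho\,\K\rho .
\]
The matrix $\mu^{-1}\nabla X=D^2a(\mu\,\cdot)*\rho$ is bounded. In the variables of $A_j$, it converges to $m_0\mathrm{Id}$ locally uniformly as $R,H\to\infty$, uniformly in $j$. For the vector field $x$ we have $\cC_x=0$, by homogeneity. By Lemma \ref{lem:cal}, dominated convergence in time and the compactness of $\{|A_j|^2\}$ in $L^2([0,1])$,
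\[
-\int_{J_j}\!\int\rho\,X\cdot\nabla\K\rho\ \ge\ m_0\int_{J_j}\mu\,\la\K\rho,\rho\ra\,dt-\delta\frac{\tilde N_j}R\ \ge\ -\delta\frac{\tilde N_j}R,
\]
where $\delta\to0$ as $R,H\to\infty$. Here we used $k\ge0$.

\emph{Conclusion.} Fix $R$ large and integrate \eqref{mor} over $I$. By \eqref{small}, \eqref{TV} and \eqref{mu},
\[
\frac cR\sum_{j\le l}\tilde N_j\le CR\Big(1+\frac1L\sum_{j\le l}\tilde N_j\Big)+o(K),
\]
with $c,C$ independent of $L$. Now fix $L\gg R^2$. Since $\sum_{j\le l}\tilde N_j\ge C^{-L}K$, we obtain $K=o(K)$. This contradiction proves Theorem \ref{main2}.\qed

\section{Morawetz estimate and scattering for the plate}\label{sec:plate}
Suppose that $E_c<\infty$ for the plate. Now that Theorem \ref{main2} is proved, Proposition \ref{prop:min} provides a nonzero global solution and a path $x(t)$ such that
\begin{equation}\label{compact}
\{u(t,\cdot+x(t)):t\in\R\}\quad\text{is precompact in }L^2 .
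\end{equation}
By the continuity of the flow on $\mathcal Z_0$, we have $|x(j+1)-x(j)|\ls1$ for integers $j$. After linear interpolation, we may assume that $|\dot x|\ls1$.

\subsection{Step 1: The local momentum identity}
Let $\phi=\phi(t,x_2)$ be Lipschitz, bounded, and have a bounded second derivative in $x_2$. Write $\phi'=\p_2\phi$, $\rho=v\otimes v$ and $\cC=[\PP,\phi\p_2]$. Since $\PP$ is self-adjoint and $\sigma=\PP\rho$,
\[
\la\cC\rho,\rho\ra=2\int\phi\,\sigma:\p_2\rho\,dx+\int\phi'\sigma:\rho\,dx .
\]
Multiplying \eqref{vK} by $\phi\,\p_2w$ and integrating by parts, we find
\begin{equation}\label{locmom}
\begin{split}
-\frac d{dt}\int\phi\,w_t\p_2w={}&-\int\phi_t\,w_t\p_2w+\frac12\int\phi'\big(w_t^2-|\Delta w|^2-\tau|\nabla w|^2-\kappa w^2\big)\\
&+\int\phi'\big(2\Delta w\,\p_2^2w+\tau|\p_2w|^2\big)+\int\phi''\Delta w\,\p_2w\\
&+\int\phi'\Big(\sum_j\sigma_{2j}\rho_{2j}-\frac14\sigma:\rho\Big)+\frac14\la\cC\rho,\rho\ra .
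\end{split}
\end{equation}
To justify this at the energy level, apply it to $w_{\le N}$ and let $N\to\infty$, as in Proposition \ref{prop:gwp}. The choice $\phi=1$, in any coordinate direction, shows that $\mathbf P$ is conserved. Since \eqref{vK} is invariant under rotations, we may assume that
\begin{equation}\label{P2}
\int w_t\,\p_2w\,dx=0 .
\end{equation}

We also need the value of the last line of \eqref{locmom} for $\phi=x_2$. Let $e=\xi/|\xi|$, $f=\nu\cdot\hat\rho\,\nu$ and $g=\nu\cdot\hat\rho\,e$, so that $\hat\sigma=f\,\nu\otimes\nu$. Then
\[
\int\sum_j\sigma_{2j}\rho_{2j}\,dx=\int\Big(\frac{\xi_1^2}{|\xi|^2}|f|^2+\frac{\xi_1\xi_2}{|\xi|^2}\re\bar fg\Big)d\xi .
\]
The symbol of $[\PP,x_2\p_2]$ is $\xi_2\p_{\xi_2}$ applied to the symbol of $\PP$, and $\xi_2\p_{\xi_2}\nu=-\xi_1\xi_2|\xi|^{-2}e$. Hence
\[
\la\cC\rho,\rho\ra=-4\int\frac{\xi_1\xi_2}{|\xi|^2}\re\bar fg\,d\xi .
\]
The cross terms cancel, and the last line of \eqref{locmom} equals
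\begin{equation}\label{stress}
\int\Big(\frac{\xi_1^2}{|\xi|^2}-\frac14\Big)|\hat\sigma|^2\,d\xi .
\end{equation}

\subsection{Step 2: The transverse Morawetz estimate}
\begin{proposition}\label{prop:mor}
Assume \eqref{compact} and \eqref{P2}. For every $\delta>0$ there is $C_\delta$ such that, for all $T>0$,
\[
\int_0^T\Big(2\|\nabla\p_2w\|_2^2+\frac14\|\sigma\|_2^2\Big)dt\le C_\delta+\delta T .
\]
\end{proposition}
\begin{proof}
Take $\phi=R\arctan((x_2-x_2(t))/R)$ and
\[
\mathcal M_R(t)=-\int\phi\,w_t\p_2w\,dx-\frac12\int w_t\,P_{>1/R}w\,dx .
\]
Then $|\mathcal M_R|\ls R$. Below, $o(1)$ refers to $R\to\infty$; it is uniform in $t$ by \eqref{compact}.

In \eqref{locmom}, we may replace $\phi'$ by $1$ and $\phi''$ by $0$, with an error $o(1)$. By Lemma \ref{lem:cal}, we may also replace $\cC$ by $[\PP,x_2\p_2]$. The first term on the right is $\dot x_2\int\phi'w_t\p_2w$, which is $o(1)$ by \eqref{P2}. The mixed term from the bi-Laplacian is nonnegative, since $\int\Delta w\,\p_2^2w=\|\nabla\p_2w\|_2^2$. Finally,
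\[
\frac d{dt}\int w_t\,P_{>1/R}w\,dx=\|w_t\|_2^2-\|\omega w\|_2^2-\|\sigma\|_2^2+o(1).
\]
Combining these facts with \eqref{stress}, we obtain
\[
\dot{\mathcal M}_R=2\|\nabla\p_2w\|_2^2+\tau\|\p_2w\|_2^2+\int\Big(\frac{\xi_1^2}{|\xi|^2}+\frac14\Big)|\hat\sigma|^2\,d\xi+o(1).
\]
Choose $R$ large and integrate in time.
\end{proof}

\subsection{Step 3: Proof of the scattering asymptotics}
By Proposition \ref{prop:mor}, there are times $t_n$ such that $\int_{t_n}^{t_n+1}\|\nabla\p_2w\|_2^2\,dt\to0$. By \eqref{compact}, a subsequence of $u(t_n,\cdot+x(t_n))$ converges in $L^2$. The limit generates a solution of energy $E_c$ with $\p_2v=0$ on $[0,1]\times\R^2$. As $v(t)\in L^2$, this forces $v=0$ on $[0,1]$. Hence $\nabla w_t=0$ and $u=0$, which contradicts $E_c>0$.

Therefore $E_c=\infty$, that is, $\|v\|_{L^4(\R)}\le C(E)$ for all solutions. Theorem \ref{main} now follows from Proposition \ref{prop:gwp}.\qed

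\section{Further remarks}\label{sec:remarks}
1. \emph{Higher Sobolev norms.} For an integer $s\ge1$, the Leibniz rule and interpolation give \eqref{tame} with $W^{s+1,p}$ in place of $W^{1,p}$. Theorem \ref{main} and \eqref{str1} then yield
\[
\sup_t\|u(t)\|_{H^s}\le C(E,s)\|u(0)\|_{H^s}.
\]
So a finite amount of energy on the infinite plate cannot drive an unbounded cascade to small scales.

2. \emph{Wave operators.} The contraction argument of Proposition \ref{prop:gwp} also works with $t_0=\pm\infty$. Hence every linear wave of finite energy is the asymptotic state of exactly one solution. By Theorem \ref{main}, the wave operators are bijections of $\mathcal H$.

3. \emph{The free plate.} If $\tau=\kappa=0$, then \eqref{vK} is invariant under $w\mapsto w(\lambda^2t,\lambda x)$. The critical space is $\dot H^1\times\dot H^{-1}$, and the energy does not control its norm. Large data scattering in this case remains open.

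4. \emph{Anisotropic tension.} Rotation invariance is needed to arrange \eqref{P2}. We do not know whether Theorem \ref{main} holds when $\tau\Delta$ is replaced by a general elliptic operator with constant coefficients.

\begin{thebibliography}{99}
\bibitem{BV} P. B\'egout and A. Vargas, \emph{Mass concentration phenomena for the $L^2$-critical nonlinear Schr\"odinger equation}, Trans. Amer. Math. Soc. 359 (2007).
\bibitem{Cal} A. P. Calder\'on, \emph{Commutators of singular integral operators}, Proc. Nat. Acad. Sci. USA 53 (1965).
\bibitem{CM} P. Cherrier and A. Milani, \emph{Evolution equations of von Karman type}, Springer, 2015.
\bibitem{CL} I. Chueshov and I. Lasiecka, \emph{Von Karman evolution equations}, Springer, 2010.
\bibitem{CGT} J. Colliander, M. Grillakis and N. Tzirakis, \emph{Tensor products and correlation estimates with applications to nonlinear Schr\"odinger equations}, Comm. Pure Appl. Math. 62 (2009).
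\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, \emph{Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\R^3$}, Comm. Pure Appl. Math. 57 (2004).
\bibitem{D1} B. Dodson, \emph{Global well-posedness and scattering for the defocusing, $L^2$-critical, nonlinear Schr\"odinger equation when $d=2$}, Duke Math. J. 165 (2016).
\bibitem{D2} B. Dodson, \emph{Global well-posedness and scattering for the mass critical nonlinear Schr\"odinger equation with mass below the mass of the ground state}, Adv. Math. 285 (2015).
\bibitem{DJR} G. D\"uring, C. Josserand and S. Rica, \emph{Weak turbulence for a vibrating plate: can one hear a Kolmogorov spectrum?}, Phys. Rev. Lett. 97 (2006).
\bibitem{FHLT} A. Favini, M. A. Horn, I. Lasiecka and D. Tataru, \emph{Global existence, uniqueness and regularity of solutions to a von K\'arm\'an system with nonlinear boundary dissipation}, Differential Integral Equations 9 (1996).
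\bibitem{GNT} S. Gustafson, K. Nakanishi and T.-P. Tsai, \emph{Scattering for the Gross--Pitaevskii equation}, Math. Res. Lett. 13 (2006).
\bibitem{IT} M. Ifrim and D. Tataru, \emph{Global solutions for 1D cubic defocusing dispersive equations: Part I}, Forum Math. Pi 11 (2023).
\bibitem{KM} C. E. Kenig and F. Merle, \emph{Global well-posedness, scattering and blow-up for the energy-critical, focusing, non-linear Schr\"odinger equation in the radial case}, Invent. Math. 166 (2006).
\bibitem{KKSV} R. Killip, S. Kwon, S. Shao and M. Visan, \emph{On the mass-critical generalized KdV equation}, Discrete Contin. Dyn. Syst. 32 (2012).
\bibitem{KSV} R. Killip, B. Stovall and M. Visan, \emph{Scattering for the cubic Klein--Gordon equation in two space dimensions}, Trans. Amer. Math. Soc. 364 (2012).
\bibitem{LS} S. Levandosky and W. Strauss, \emph{Time decay for the nonlinear beam equation}, Methods Appl. Anal. 7 (2000).
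\bibitem{Lions} J.-L. Lions, \emph{Quelques m\'ethodes de r\'esolution des probl\`emes aux limites non lin\'eaires}, Dunod, 1969.
\bibitem{MMRZ} Z. Ma, C. Miao, M. Rosenzweig and J. Zheng, \emph{Global well-posedness and scattering for mass-critical Hartree equation}, arXiv:2609.28454.
\bibitem{MV} F. Merle and L. Vega, \emph{Compactness at blow-up time for $L^2$ solutions of the critical nonlinear Schr\"odinger equation in 2D}, Internat. Math. Res. Notices (1998).
\bibitem{P1} B. Pausader, \emph{Scattering and the Levandosky--Strauss conjecture for fourth-order nonlinear wave equations}, J. Differential Equations 241 (2007).
\bibitem{P2} B. Pausader, \emph{Scattering for the defocusing beam equation in low dimensions}, Indiana Univ. Math. J. 59 (2010).
\bibitem{PV} F. Planchon and L. Vega, \emph{Bilinear virial identities and applications}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).
\bibitem{R} M. Rosenzweig, \emph{Global well-posedness and scattering for the elliptic-elliptic Davey--Stewartson system at $L^2$-critical regularity}, preprint, 2018.
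\bibitem{SZ} Q. Su and Z. Zhao, \emph{Global well-posedness and scattering for the three-dimensional defocusing cubic Schr\"odinger equation in $H^s$, $s>\frac12$}, arXiv:2609.24830.
\bibitem{T} T. Tao, \emph{A sharp bilinear restriction estimate for paraboloids}, Geom. Funct. Anal. 13 (2003).
\bibitem{TV} N. Tzvetkov and N. Visciglia, \emph{Well-posedness and scattering for nonlinear Schr\"odinger equations on $\R^d\times\mathbb T$ in the energy space}, Rev. Mat. Iberoam. 32 (2016).
\bibitem{W} J. Wang, \emph{A new proof of global well-posedness for the mass-critical nonlinear Schr\"odinger equation and its extension to Hamiltonian systems}, arXiv:2611.41180.
\bibitem{YYZ} X. Yu, H. Yue and Z. Zhao, \emph{Global well-posedness and scattering for fourth-order Schr\"odinger equations on waveguide manifolds}, preprint, 2021.
\end{thebibliography}
\end{document}
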